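\documentclass[a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\Frac{Frac}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Tr{Tr}
\newcommand\WW{\mathbb W}
\newcommand\Qp{\mathbb Q_p}
\newcommand\der{\mathrm{der}}
\newcommand\perf{\mathrm{perf}}
\newcommand\fg{\mathfrak g}
\newcommand\fm{\mathfrak m}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\title{Local monodromy of Newton strata in loop groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A formal branch of an Iwahori double coset, or of the closure of a Newton stratum in it, carries a $p$-adic Galois representation. The Hodge-Newton decomposition confines its image to a group which is described by a Levi subgroup. We show that, up to finite index, there is no other constraint. This holds for every reductive group over a $p$-adic field, every admissible subset of its loop group and every point of that subset.
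\end{abstract}

Let $F$ be a finite extension of $\Qp$ with uniformizer $\pi$ and residue field $\mathbb F_q$, and put $k=\overline{\mathbb F}_q$. For a perfect $k$-algebra $B$, we denote the ring of $\mathcal O_F$-Witt vectors by $\WW(B)$ and its $q$-Frobenius by $\sigma$. Every element of $L(B)=\WW(B)[1/\pi]$ has a unique expansion $\sum_i\pi^i[x_i]$, and we call the $x_i\in B$ its \emph{digits}. Put $\breve F=L(k)$. We fix a connected reductive group $G$ over $F$ and a $\sigma$-stable Iwahori subgroup $I\subseteq G(\breve F)$, with congruence subgroups $I_m$.

An element $b\in G(\breve F)$ has a $\sigma$-conjugacy class $[b]$, a dominant and Galois invariant Newton point $\nu(b)$, and a $\sigma$-centralizer $G_b$ with
\[
G_b(F)=\{j\in G(\breve F)\mid j^{-1}b\sigma(j)=b\}.
\]
The group $G_b$ is a form of the centralizer $M_{\nu(b)}$ of the Newton point \cite{Kot85}. We write $\Phi\supseteq\Phi^+\supseteq\Delta$ for the absolute roots, positive roots and simple roots of $G$. A subset $J\subseteq\Delta$ defines a root system $\Phi_J$ and, over an algebraically closed field, a parabolic subgroup $P_J^-=M_JN_J^-$ containing all negative root groups.

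The Newton strata $[b]\cap IxI$ of an Iwahori double coset can be badly behaved. For instance, the closure of a stratum need not be a union of strata \cite{TV21}. Much of what is known in general is phrased in terms of Levi subgroups. G\"ortz-He-Nie \cite{GHN15} show that these give the only obstruction for $IxI$ to meet the basic class. Schremmer \cite{Sch23} shows that for a $(J,w,\sigma)$-alcove element $x$, the strata correspond bijectively to those of a double coset in the Levi subgroup for $J$. Here we ask whether Levi subgroups also control how one stratum approaches another. The basic invariant of such a degeneration is its $p$-adic monodromy.

\begin{definition}\label{def:branch}
\begin{enumerate}[(a)]
\item A subset $Z$ of a finite union of Iwahori double cosets is \emph{admissible} if, for some $m\geq1$, we have $I_mZ=Z$ and $I_m\backslash Z$ is locally closed in the perfect ind-scheme $I_m\backslash G(\breve F)$ of \cite{Zhu17,BS17}.
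\item Let $g\in Z$. Near $g$, write $Z\cong I_m\times Z_0^{\perf}$ with $Z_0$ affine of finite type and $g=(1,z)$. Choose coordinates $I_m\cong\Spec k[t_1,t_2,\dotsc]^{\perf}$ centred at $1$ and compatible with the congruence filtration. A \emph{formal branch} of $Z$ at $g$ is a ring
\[
R=\bigcup_n R_0[[t_1,\dotsc,t_n]]^{\perf},
\]
where $R_0$ is the quotient of $\widehat{\mathcal O}_{Z_0,z}$ by a minimal prime, together with the tautological element $\gamma\in G(L(R))$.
\item Let $\Omega$ be an algebraic closure of $\Frac R$. Write $\gamma=h^{-1}b\sigma(h)$ with $b\in G(\breve F)$ and $h\in G(L(\Omega))$. We call $[b]$ the \emph{generic class} of the branch. The \emph{local monodromy group} $\Pi$ is the image of the continuous homomorphism
\[
\Gal(\Omega/\Frac R)\rightarrow G_b(F),\qquad \tau\mapsto h\,\tau(h)^{-1}.
\]
\end{enumerate}
\end{definition}
Iwahori and parahoric double cosets are admissible. So are their Newton strata \cite[Appendix]{He16}, as well as closures and irreducible components of admissible sets. The formal branches are just the irreducible components of the completions of the $I_n\backslash Z$ at $g$, in the limit over $n$. In (c), we use that $\sigma$-conjugacy classes and $\sigma$-centralizers do not change under extension of algebraically closed fields \cite[Section~1]{RR96}.

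Put $\nu=\nu(b)$ and $\nu'=\nu(g)$. By \cite[Theorem~3.6]{RR96}, we have $\nu-\nu'=\sum_{\alpha\in\Delta}c_\alpha\alpha^\vee$ with all $c_\alpha\geq0$. Define
\[
J=\{\alpha\in\Delta\mid c_\alpha>0\},\qquad K=J\cup\{\alpha\in\Delta\mid\langle\nu',\alpha\rangle=0\},\qquad S=M_J^{\der}N_K^-.
\]
For $\alpha\in K\setminus J$, we have $0\leq\langle\nu,\alpha\rangle=\sum_{\beta\in J}c_\beta\langle\beta^\vee,\alpha\rangle$, so $\alpha$ is orthogonal to $J$. Hence $M_J^{\der}$ is normal in $M_K$, and the normalizer of $S$ is $P_K^-$. Our main result is that $S$ determines the local monodromy, whatever the set $Z$ may be.

\begin{theorem}\label{thm:main}
Consider any formal branch of any admissible subset of $G(\breve F)$. Let $H\subseteq G_b$ be the Zariski closure of its local monodromy group $\Pi$. Then $\Pi$ is open in $H(F)$. Over an algebraically closed field, $H$ is conjugate in $G_b\cong M_\nu$ to the connected group $S\cap M_\nu$, of dimension
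\[
d=\#J+\#\{\alpha\in\Phi_J\cup(\Phi^+\setminus\Phi_K)\mid\langle\nu,\alpha\rangle=0\}.
\]
In particular, $\Pi$ is an open subgroup of $G_b(F)\cap G^{\der}(\breve F)$ if and only if $J=\Delta$.
\end{theorem}

The condition $J=\Delta$ says that the pair $(\nu,\nu')$ is Hodge-Newton irreducible. For $G=\mathrm{GL}_n$, it means that the two Newton polygons meet only at their end points. Then $G_b(F)=\prod_\lambda\mathrm{GL}_{m_\lambda}(D_\lambda)$, with one division algebra for each slope, and $\Pi$ is open in the kernel of the product of the reduced norms.

The problem of determining local $p$-adic monodromy starts with Igusa's theorem \cite{Igu68} on the deformations of a supersingular elliptic curve. Gross \cite{Gro79}, Chai \cite{Cha00} and Strauch \cite{Str10} treat one-dimensional formal groups. Tian \cite{Tia09} and Lau \cite{Lau10} treat the \'etale part of the universal deformation of a connected $p$-divisible group, the latter on all $p$-rank strata. Achter-Norman \cite{AN10} treat a single slope of multiplicity one. These results concern $p$-divisible groups, hence minuscule double cosets of a hyperspecial subgroup. We also mention the global theorems on leaves in Shimura varieties \cite{CO11,vHX21}, and the local theorem of D'Addezio-van Hoften \cite{DvH22} on $F$-isocrystals with constant Newton polygon.

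Theorem~\ref{thm:main} places no condition on the group, the double coset, the stratum or the point. Its proof uses neither a global family nor a connection. The theorem does not give the exact image, which several of the above papers do in their cases, and we do not treat local fields of positive characteristic.

The upper bound for $\Pi$ is a form of Katz' Hodge-Newton argument \cite{Kat79}. For the lower bound, we restrict $\gamma$ to a valuation ring and perturb it generically. The monodromy of the perturbation is at least as large as the orthogonal complement of the infinitesimal automorphisms defined over the valuation ring. We then show that automorphisms which survive all perturbations come from a Levi subgroup. The subspace $\mathfrak q$ in this last step is an analogue of the $\dagger$-hull of Tsuzuki \cite{Tsu23} and D'Addezio \cite{DA23}. Lemma~\ref{lem:integral} below is in the spirit of de Jong \cite{dJ98}.

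We begin by isolating the properties of formal branches that we need. Fix a $\Qp$-basis $e_1,\dotsc,e_r$ of $\fg=\Lie G$. Let $C\supseteq k$ be an algebraically closed field, complete for a non-trivial non-archimedean absolute value, with valuation ring $\mathcal O_C$ and maximal ideal $\fm_C$. We associate to it the ring
\[
B=\mathcal O_C\langle y_1^{1/p^\infty},\dotsc,y_r^{1/p^\infty}\rangle,
\]
the completion $E$ of $\Frac B$ for the Gauss norm, and a completed algebraic closure $C'$ of $E$. For $0\neq s\in\fm_C$, put
\[
Y_s=\sum_{j=1}^r[sy_j]\,e_j\in\fg\otimes_FL(B).
\]

\begin{definition}\label{def:versal}
Let $R_0$ be a complete noetherian local $k$-domain with residue field $k$. Let $R$ be $R_0^{\perf}$ or $\bigcup_nR_0[[t_1,\dotsc,t_n]]^{\perf}$, and let $\gamma\in G(L(R))$. An \emph{arc} is an injective local $k$-homomorphism $\iota:R\rightarrow\mathcal O_C$, for some $C$ as above.

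We call $(R,\gamma)$ \emph{versal} if for every arc $\iota$, there is $0\neq s\in\fm_C$ with the following property. For all large $n$, there is an injective local $k$-homomorphism $\iota_n:R\rightarrow\mathcal O_E$ such that $\iota_n(\gamma)$ is $\sigma$-conjugate under $G(L(\mathcal O_E))$ to $\exp(\pi^nY_s)\iota(\gamma)$.
\end{definition}
Arcs always exist. Indeed, choose a discrete valuation $v_0$ dominating $R_0$, trivial if $R_0=k$, and extend it by $\sum a_\mu t^\mu\mapsto\min(v_0(a_\mu)+|\mu|)$. Observe that each $\iota_n:R\rightarrow\mathcal O_{C'}$ is again an arc.

\begin{lemma}\label{lem:versal}
Formal branches of admissible sets are versal.
\end{lemma}
\begin{proof}
Take any $s$, and let $\iota(t)\in I_m(\mathcal O_C)$ be the point with coordinates $\iota(t_i)$. For large $n$, the element $\exp(\pi^nY_s)\iota(t)$ lies in $I_m(B)$. It is trivial modulo $\fm_CB$, so its coordinates $t_i'$ are topologically nilpotent. Define $\iota_n:R\rightarrow B$ by $\iota$ on $R_0$ and by $t_i\mapsto t_i'$. Then $\iota_n(\gamma)=\exp(\pi^nY_s)\iota(\gamma)$. A local homomorphism from a noetherian local ring to $\mathcal O_C$ is continuous, so setting $y=0$ recovers $\iota$. Hence $\iota_n$ is injective.
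\end{proof}

By a \emph{twisted representation}, we mean a representation $V$ of $G$ over $F$ together with a $G$-equivariant $F$-linear automorphism $\delta$. Let $\mathcal O$ be a perfect $k$-domain with algebraically closed fraction field $C$, and let $\gamma\in G(L(\mathcal O))$. Then $V\otimes L(C)$ is an isocrystal with Frobenius $\varphi=\delta\gamma\sigma$. We call a vector \emph{horizontal} if it is fixed by $\varphi$, and \emph{integral} if it lies in $V\otimes L(\mathcal O)$. The horizontal vectors form an $F$-structure of the slope zero part, which is unchanged when $C$ is enlarged.

We call an $L(C)$-subspace \emph{rational} if it is spanned by integral vectors, i.e.\ defined over $\Frac L(\mathcal O)$. The map $\varphi$ permutes the rational subspaces. If $C$ is valued, then a sequence in $L(C)$ \emph{converges weakly} if it is $\pi$-adically bounded and each digit converges. The ring operations respect weak limits.

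\begin{lemma}\label{lem:integral}
Let $v\in V\otimes L(C)$ be horizontal. Then $v$ is integral in each of the following cases.
\begin{enumerate}[(a)]
\item The ring $\mathcal O$ is completely integrally closed, and all slopes of $V\otimes L(C)$ are $\leq0$.
\item We have $\mathcal O=\mathcal O_C$, and $v$ spans a rational line.
\end{enumerate}
\end{lemma}
\begin{proof}
Identify $V=F^n$ and scale $v$ so that $v=\sum_{i\geq0}\pi^i[v_i]$ with $v_i\in C^n$. For $t\in\mathcal O$, we have $tv_i\in\mathcal O^n$ for all $i\leq N$ if and only if $[t]v\in\WW(\mathcal O)^n+\pi^{N+1}\WW(C)^n$. This condition is preserved by matrices over $\WW(\mathcal O)$. So if $\pi^c\sigma^j(v)$ is the image of $v$ under such a matrix, with $c\geq0$, then
\begin{equation}\tag{$\ast$}
tv_i\in\mathcal O^n\text{ for all }i\leq N+c\quad\Longrightarrow\quad tv_i^{q^j}\in\mathcal O^n\text{ for all }i\leq N.
\end{equation}
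Write $\varphi^j=A_j\sigma^j$ with $A_j\in\mathrm{GL}_n(L(\mathcal O))$, so that $\sigma^j(v)=A_j^{-1}v$.

(a) The slope condition says that the $A_j^{-1}$ are $\pi$-adically bounded. Thus $(\ast)$ holds with $c$ independent of $j$. Given $i$, we find $t\neq0$ with $tv_i^{q^j}\in\mathcal O^n$ for all $j$. Since $\mathcal O$ is normal, the same holds for all powers of the entries of $v_i$. These entries are therefore almost integral, and they lie in $\mathcal O$.

(b) Choose an integral generator $w$ of the line. Its slope is zero, so $\varphi w=(x/y)w$ with $x,y\in\WW(\mathcal O_C)$ not divisible by $\pi$. Choose $x',y'\in\WW(C)^\times$ with $\sigma(x')=xx'$ and $\sigma(y')=yy'$. They lie in $\WW(\mathcal O_C)$, by $(\ast)$ with $c=0$. The vector $(y'/x')w$ is horizontal, hence an $F$-multiple of $v$. So we may assume $x'v\in\WW(\mathcal O_C)^n$.

Let $x_0\neq0$ be the zeroth digit of $x'$. Expanding $1/x'$ as a geometric series gives $x_0^{N+1}v_i\in\mathcal O_C^n$ for all $i\leq N$. Now $(\ast)$ applies with $c=c_0j$ for a constant $c_0$. We get $x_0^{i+c_0j+1}v_i^{q^j}\in\mathcal O_C^n$ for all $j$. Letting $j\rightarrow\infty$, we conclude $v_i\in\mathcal O_C^n$.
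\end{proof}

Next we study a generic perturbation to first order. Let $\gamma\in G(L(\mathcal O_C))$ and $Y=Y_s$. Write
\[
\fg\otimes L(C)=\fg_{<0}\oplus\fg_0\oplus\fg_{>0}
\]
for the slope decomposition of the adjoint representation. Let $\mathfrak j\subseteq\fg_0$ be the space of horizontal vectors, and $\mathfrak a\subseteq\mathfrak j$ the subspace of integral ones. If $\gamma$ is $\sigma$-conjugate to $b$ over $L(C)$, then $\mathfrak j\cong\Lie G_b$. We denote the trace form of a faithful representation of $G$ by $(\cdot,\cdot)$. It is non-degenerate, pairs opposite slopes with each other and is $F$-valued on $\mathfrak j$.

By the Dieudonn\'e-Manin classification, there is $X\in\fg\otimes L(C')$ with $(\varphi-1)X=Y$. For $\tau\in\Gal(\overline E/E)$, we have $\tau X-X\in\mathfrak j$. Let $\mathfrak d$ be the $\Qp$-span of these elements.

\begin{lemma}\label{lem:generic}
\begin{enumerate}[(a)]
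\item Let $\xi\in\mathfrak j$ satisfy $\Tr_{F/\Qp}(\xi,\mathfrak d)=0$. Then all digits of the elements $a_j=(\xi,[s]e_j)$ lie in $\fm_C$, and $\xi\in\mathfrak a$. Consequently $\dim_{\Qp}\mathfrak d\geq\dim_{\Qp}\mathfrak j/\mathfrak a$.
\item Let $v$ be an integral horizontal vector of a twisted representation. Assume that $Xv-u$ is integral over $\mathcal O_{C'}$ for some horizontal vector $u$. Then the subspace $\fg_{<0}v+L(C)\mathfrak dv$ is rational.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The element $x=(\xi,X)$ satisfies $\sigma x-x=\sum_j[y_j]a_j$. Let $W$ denote the $p$-typical Witt vectors, with Frobenius $\phi$. Write $q=p^f$, and let $\tr:L(C')\rightarrow W(C')[1/p]$ be the trace. Then $x'=\sum_{i=0}^{f-1}\phi^i(\tr x)$ satisfies
\[
\phi x'-x'=\sum_j[y_j]a_j',\qquad \tau x'-x'=\Tr_{F/\Qp}(\xi,\tau X-X)=0,
\]
where $a_j'=\tr a_j$. Since $E$ is perfect and complete, we get $x'\in W(E)[1/p]$.

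Suppose that some digit of some $a_j'$ is not in $\fm_C$. The map $\phi-1$ is bijective on $W(\fm_E)[1/p]$, with inverse $-\sum_{i\geq0}\phi^i$. We may therefore discard all digits before the first offending one. After scaling by a power of $p$, we then have $a_j'\in W(C)$, with zeroth digits $\bar a_j$ such that $\max_j|\bar a_j|\geq1$. Changing $x'$ by an element of $\Qp$, we also have $x'\in W(E)$. Hence the equation
\[
z^p-z=\sum_j\bar a_jy_j
\]
has a solution in $E$. Now $E$ is the completed perfection of the completion $E_0$ of $C(y_1,\dotsc,y_r)$, so the two fields have the same absolute Galois group. Thus $z\in E_0$.

The residue field of $E_0$ is a rational function field in $y_1,\dotsc,y_r$. Choose $c\in C$ with $|c|^p=\max_j|\bar a_j|$, and let $\bar z$ be the residue class of $z/c$. If $|c|=1$, then $\bar z^p-\bar c^{1-p}\bar z$ is a non-zero linear form. If $|c|>1$, then $\bar z^p$ is a non-zero linear form. Both are impossible for degree reasons.

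So all digits of all $\tr a_j$ lie in $\fm_C$. Since the $e_j$ form a $\Qp$-basis, the same holds for $\tr(\lambda a_j)$ with $\lambda\in F$, and hence for the $a_j$. In particular $[s]\xi$ is integral, and $\xi\in\mathfrak a$ by Lemma~\ref{lem:integral}~(b).

(b) Put $w=Xv-u$. The vectors $(\tau X-X)v=\tau w-w$ are integral, so $D=L(C)\mathfrak dv$ is rational. Let $\lambda$ be an integral linear form on $V\otimes L(C)$ which vanishes on $D$. We compute $\lambda(w)$, using the subscripts $-,0,+$ for the components in the slope decomposition. We have the $\pi$-adically convergent series
\[
X_-=\sum_{i<0}\sum_j[y_j^{q^i}]\varphi^i([s]e_{j,-}),\qquad X_+=-\sum_{i\geq0}\sum_j[y_j^{q^i}]\varphi^i([s]e_{j,+}).
\]
The linear form $X'\mapsto\lambda(X'v)$ on $\fg_0$ vanishes on $\mathfrak d$. It is therefore an $L(C)$-linear combination of forms $(\xi,\cdot)$ with $\xi\in\mathfrak j$ orthogonal to $\mathfrak d$. For such $\xi$, part (a) shows that the series
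\[
-\sum_{i\geq0}\sum_j[y_j^{q^i}]\sigma^i(a_j)
\]
converges weakly. It has the same image under $\sigma-1$ as $(\xi,X_0)$, so the two differ by an element of $F$. Altogether,
\[
\lambda(w)=c_0+\sum_{i\in\mathbb Z}\sum_j[y_j^{q^i}]c_{i,j},\qquad c_{-1,j}=\lambda\bigl(\varphi^{-1}([s]e_{j,-})v\bigr),
\]
with coefficients in $L(C)$ which tend weakly to zero.

We claim that all coefficients lie in $L(\mathcal O_C)$. After scaling, they lie in $\WW(C)$. The zeroth digit of $\lambda(w)$ is a series in distinct monomials, of Gauss norm $\leq1$. So the zeroth digit of each coefficient lies in $\mathcal O_C$. Subtracting the Teichm\"uller lifts of these digits and dividing by $\pi$, we obtain the claim by induction.

Since $c_{-1,j}\in L(\mathcal O_C)$ for every $\lambda$, the image of $\varphi^{-1}([s]e_{j,-})v$ modulo $D$ is defined over $\Frac L(\mathcal O_C)$. The vectors $\varphi^{-1}([s]e_{j,-})$ span $\fg_{<0}$, so (b) follows.
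\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove the theorem for every versal pair $(R,\gamma)$, with $g\in G(\breve F)$ the reduction of $\gamma$. This suffices by Lemma~\ref{lem:versal}. Once an arc $\iota$ has been chosen, we write $\gamma$ for $\iota(\gamma)$ and $\nu_\gamma$ for its Newton cocharacter over $L(C)$.

The following observation will be used twice. Let $Q$ be a parabolic subgroup of $G$ over an algebraic closure of $L(C)$. Suppose that $Q$ is normalized by $\nu_\gamma$ and that $\fg_{<0}\subseteq\Lie Q$. Then $Q$ contains the image of $\nu_\gamma$, and hence a Borel subgroup of its centralizer. Together with the unipotent group of $\fg_{<0}$, this gives a Borel subgroup of $G$ inside $Q$. Taking it as the negative Borel subgroup, we have $\nu_\gamma=\nu$ and $Q=P^-_{K'}$ for some $K'\subseteq\Delta$. We then say that $Q$ is in \emph{standard position}.

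\medskip\noindent\emph{Step 1: The upper bound.}
Let $\chi$ run through a finite set of generators of the monoid of dominant characters orthogonal to the coroots of $J$. Choose a representation $V_\chi$ over $F$ whose geometric constituents have the Galois conjugates of $-\chi$ as their lowest weights. Its smallest slope is $-\langle\nu,\chi\rangle=-\langle\nu',\chi\rangle$, both for $b$ and for $g$. Tensor it with a constant isocrystal of slope $\langle\nu,\chi\rangle$, and let $V$ be the sum of the resulting twisted representations. Then $V$ has slopes $\geq0$ for both $b$ and $g$.

Conjugate so that the Newton cocharacter of $g$ is $\nu'$. The slope zero part for $g$ is then the $M_K$-module generated by the lowest weight vectors. Its pointwise stabilizer contains $S$, is normalized by $M_K$, and lies in the common stabilizer $M_J^{\der}N_J^-$ of the lowest weight vectors. Its quotient by $S$ is thus a normal unipotent subgroup of the reductive group $M_K/M_J^{\der}$. So this stabilizer equals $S$. Replacing $V$ by a sum of copies of itself, we obtain one vector $\bar w\in V\otimes\breve F$, horizontal for $g$, whose stabilizer is geometrically conjugate to $S$.

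Choose an arc. All digits of $\varphi\bar w-\bar w$ lie in $\fm_C$. The matrices of the $\varphi^j$ are integral and $\pi$-adically bounded, because the slopes are $\geq0$. Hence the sequence
\[
\varphi^j(\bar w)=\gamma\sigma(\gamma)\cdots\sigma^{j-1}(\gamma)\bigl(g\sigma(g)\cdots\sigma^{j-1}(g)\bigr)^{-1}\bar w
\]
converges weakly to an integral horizontal vector $w$ with reduction $\bar w$. This limit is an $L(\mathcal O_C)$-point of the Zariski closure of the orbit $G\bar w$. It specializes into the open orbit, so its generic point lies in that orbit as well. Thus the stabilizer $S_w\subseteq G_{L(C)}$ of $w$ is geometrically conjugate to $S$.

Each component of $w$ has the smallest $\nu_\gamma$-weight in its $V_\chi$. So $\nu_\gamma$ normalizes $S_w$, and $\fg_{<0}\subseteq\Lie S_w$. Putting the normalizer of $S_w$ in standard position, we get $S_w=S$.

It remains to see that $w$ is Galois invariant. Let $R^+$ be the integral closure of $R$ in $\Omega$, and extend the arc to $R^+$. As $R$ is strictly henselian, $R^+$ is local with residue field $k$. It is also completely integrally closed. Indeed, this holds for the absolute integral closure $R_n^+$ of $R_0[[t_1,\dotsc,t_n]]$, since normalizations in finite extensions are noetherian. Moreover $R^+\cap\Frac R_n^+=R_n^+$, since $R^+$ retracts onto $R_n^+$.

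By Lemma~\ref{lem:integral}~(a), every horizontal $\xi\in V^\ast\otimes L(\Omega)$ is integral over $R^+$. It therefore has a reduction $\bar\xi$, and $\tau\xi$ has the same reduction for every $\tau\in\Gal(\Omega/\Frac R)$. The value $\xi(w)$ lies in $F$, so it equals $\bar\xi(\bar w)$. Hence $(\tau\xi)(w)=\xi(w)$ for all $\xi$, which means $\tau w=w$. We conclude that $h^{-1}\Pi h$ fixes $w$, so that
\[
H\subseteq S\cap M_\nu.
\]
The group on the right is the semidirect product of a Levi subgroup of $M_J^{\der}$ with $N_K^-\cap M_\nu$. It is connected of dimension $d$.

\medskip\noindent\emph{Step 2: For every arc, we have $\dim\Pi\geq\dim_{\Qp}\mathfrak j/\mathfrak a$.}
Here $\dim\Pi$ is the dimension as a $p$-adic Lie group. Choose $s$ as in Definition~\ref{def:versal}, and let $Y$ and $X$ be as in Lemma~\ref{lem:generic}. For $\pi$-adically small $X'\in\fg\otimes L(C')$, the Baker-Campbell-Hausdorff formula gives
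\[
\exp(X')^{-1}\gamma\,\sigma(\exp X')=\exp\bigl((\varphi-1)X'+\varepsilon(X')\bigr)\gamma,
\]
where $\varepsilon(0)=0$ and $|\varepsilon(X')-\varepsilon(X'')|\leq\mathrm{const}\cdot\max(|X'|,|X''|)\,|X'-X''|$. The map $\varphi-1$ is a surjective, hence open, endomorphism of an $F$-Banach space. The usual successive approximation (compare \cite{HV11}) yields, for large $n$, elements
\[
g_n=\exp\bigl(\pi^nX+O(\pi^{2n})\bigr)\quad\text{with}\quad g_n^{-1}\gamma\sigma(g_n)=\exp(\pi^nY)\gamma.
\]
The monodromy group $\Pi_n$ of $\exp(\pi^nY)\gamma$ over $E$ is conjugate to the group of all $g_n\tau(g_n)^{-1}$ with $\tau\in\Gal(\overline E/E)$. We have
\[
\lim_{n\rightarrow\infty}\pi^{-n}\log\bigl(g_n\tau(g_n)^{-1}\bigr)=X-\tau X.
\]
Choose finitely many $\tau$ for which these limits form a basis of $\mathfrak d$. For large $n$, the corresponding logarithms are $\Qp$-linearly independent, so $\dim\Pi_n\geq\dim_{\Qp}\mathfrak d$. The embedding $\iota_n:\Frac R\rightarrow E$ identifies $\Pi_n$ with a closed subgroup of $\Pi$. Now apply Lemma~\ref{lem:generic}~(a).

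\medskip\noindent\emph{Step 3: The choice of the arc.}
Consider the twisted representations $(\Lambda^a\fg,\pi^l)$ with $a\geq0$ and $l\in\mathbb Z$. Only finitely many of them have a slope zero part for $b$. Among all arcs, choose one which minimizes the sum of the dimensions of their spaces of integral horizontal vectors. We claim that every integral horizontal vector $v$ in such a representation $V$ satisfies the assumption of Lemma~\ref{lem:generic}~(b).

Write the space of horizontal vectors as $V_0\oplus V_1$, where $V_0$ consists of the integral ones. Since $L(\mathcal O_{C'})$ is $\pi$-adically closed in $L(C')$, the quotient $V\otimes\bigl(L(C')/L(\mathcal O_{C'})\bigr)$ is an $F$-Banach space. Let $f$ and $f_n$ be the maps from $V_0\oplus V_1$ to this quotient given by $u\mapsto u$ and $u\mapsto g_n^{-1}u$. Then
\[
f_n=f-\pi^nX+O(\pi^{2n}),
\]
and $\ker f_n$ is isomorphic to the space of integral horizontal vectors for the arc $\iota_n$.

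The map $f$ is injective on the finite-dimensional space $V_1$, so it is bounded below there. The same bound holds for $f_n$ when $n$ is large. Thus $\dim\ker f_n\leq\dim V_0$. By the minimality of our arc, equality holds for each $V$. Hence there are $u_n\in V_1$ with $f_n(v+u_n)=0$. Since $f_n(v)=O(\pi^n)$, we have $u_n=O(\pi^n)$. A subsequence of $\pi^{-n}u_n$ converges to some $u\in V_1$. Dividing $f_n(v+u_n)=0$ by $\pi^n$ and passing to the limit, we find that $Xv-u$ is integral. This proves the claim.

\medskip\noindent\emph{Step 4: For this arc, we have $\dim_F\mathfrak j/\mathfrak a\geq d$.}
Let $\mathfrak r$ be the largest rational subspace of $\fg_{\leq0}$. Then $\mathfrak q=\mathfrak r^\perp$ is the smallest rational subspace containing $\fg_{<0}$. Both are $\varphi$-stable, hence graded by slopes, and $\mathfrak a\subseteq\mathfrak r$. The smallest algebraic Lie subalgebra containing $\mathfrak r$ is rational and contained in $\fg_{\leq0}$. So $\mathfrak r$ is itself an algebraic Lie subalgebra.

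The line $\Lambda^{\dim\mathfrak r}\mathfrak r$ is rational and $\varphi$-stable. After twisting by a power of $\pi$, it has a horizontal generator $v$, which is integral by Lemma~\ref{lem:integral}~(b). By Step~3 and Lemma~\ref{lem:generic}~(b), the subspace
\[
\{X'\in\fg\otimes L(C)\mid X'v\in\fg_{<0}v+L(C)\mathfrak dv\}
\]
is rational. It contains $\fg_{<0}$, and therefore $\mathfrak q$. Hence $\mathfrak q$ lies in the sum of $\fg_{\leq0}$ and the annihilator of $v$. This annihilator normalizes $\mathfrak r$. So the rational subspace $[\mathfrak q,\mathfrak r]$ lies in $\fg_{\leq0}$, which means
\[
[\mathfrak q,\mathfrak r]\subseteq\mathfrak r.
\]
By invariance of the trace form, we get $[\mathfrak q,\mathfrak q]\subseteq\mathfrak q$. In the same way, $[\mathfrak r,\mathfrak r]\subseteq\mathfrak r$ gives $[\mathfrak r,\mathfrak q]\subseteq\mathfrak q$. Thus $\mathfrak p=\mathfrak q+\mathfrak r$ is a Lie subalgebra with ideals $\mathfrak q$ and $\mathfrak r$.

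Its orthogonal complement $\mathfrak n=\mathfrak q\cap\mathfrak r$ is the radical of the trace form on $\mathfrak r$. In characteristic zero, the trace form is non-degenerate on the Lie algebra of any reductive subgroup. So $\mathfrak n$ is the Lie algebra of the unipotent radical of the group belonging to $\mathfrak r$. It lies in the nilradical of some Borel subalgebra, which is then contained in $\mathfrak p=\mathfrak n^\perp$. Hence $\mathfrak p$ is parabolic with nilradical $\mathfrak n$. It is graded and contains $\fg_{<0}$, so in standard position we have $\mathfrak p=\Lie P_{K'}^-$.

We show that $J\subseteq K'$. Let $\chi$ be the sum of the roots in $\Phi^+\setminus\Phi_{K'}$. The line $\Lambda^{\dim\mathfrak n}\mathfrak n$ generates an irreducible subrepresentation of $\Lambda^{\dim\mathfrak n}\fg\otimes L(C)$ with lowest weight $-\chi$. This subrepresentation is stable under $G$ and $\varphi$, hence under $\sigma$, so it is defined over $F$. Twist it by $\pi^{\langle\nu,\chi\rangle}$. Its slopes are then $\geq0$, and the line has a horizontal generator $v'$. Choose a horizontal linear form $\xi$ with $\xi(v')=1$. Both $v'$ and $\xi$ are integral by Lemma~\ref{lem:integral}. So the reduction of $v'$ is a non-zero horizontal vector for $g$. The smallest slope for $g$ is $\langle\nu-\nu',\chi\rangle$, and we conclude
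\[
\sum_{\alpha\in J}c_\alpha\langle\alpha^\vee,\chi\rangle\leq0.
\]
The number $\langle\alpha^\vee,\chi\rangle$ is zero for $\alpha\in K'$ and positive for the other simple roots. Thus $J\subseteq K'$.

The decomposition $\mathfrak p/\mathfrak n=\mathfrak q/\mathfrak n\oplus\mathfrak r/\mathfrak n$ into ideals splits $K'$ into orthogonal subsets $K_{\mathfrak q}$ and $K_{\mathfrak r}$. Since $\mathfrak r\subseteq\fg_{\leq0}$, we have $\langle\nu,\alpha\rangle=0$ for $\alpha\in K_{\mathfrak r}$. So $\eta=\sum_{\beta\in K_{\mathfrak r}}c_\beta\beta^\vee$ satisfies
\[
\langle\eta,\alpha\rangle=\langle\nu-\nu',\alpha\rangle=-\langle\nu',\alpha\rangle\leq0\qquad\text{for all }\alpha\in K_{\mathfrak r}.
\]
An antidominant non-negative combination of simple coroots is zero. Hence $\eta=0$, which gives $J\subseteq K_{\mathfrak q}$ and $K_{\mathfrak r}\subseteq K$. The first inclusion shows $\Lie M_J^{\der}\subseteq\mathfrak q$. By the second, a negative root outside $\Phi_K$ lies in $\Phi_{K_{\mathfrak q}}$ or outside $\Phi_{K'}$. So $\Lie N_K^-\subseteq\mathfrak q$ as well.

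Therefore $\mathfrak q\cap\fg_0$ contains $\Lie(S\cap M_\nu)$ and has dimension at least $d$. It is orthogonal to $\mathfrak a\otimes_FL(C)$, which completes Step~4.

\medskip
Steps 2 and 4 give $\dim\Pi\geq[F:\Qp]\,d$. Together with Step~1, this shows that $H=S\cap M_\nu$ and that $\Pi$ is open in $H(F)$. If $J=\Delta$, then $S=G^{\der}$. Otherwise, the rank $\#J$ of $H$ is smaller than the rank of $M_\nu\cap G^{\der}$. This proves the last assertion.
\end{proof}

As a first consequence, the alcove elements of G\"ortz-He-Nie \cite{GHN15} can be recognized by their monodromy. We use their notion in the form of \cite[Definition~1]{Sch23}, and call a $(J_0,w,\sigma)$-alcove element \emph{proper} if $J_0$ defines a proper Levi subgroup. The double coset $IxI$ is irreducible and homogeneous. So it has one formal branch at each point, whose generic class is the generic class $[b_x]$ of $IxI$.

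\begin{corollary}
Assume that $G$ is quasi-split with $F$-simple adjoint group, and that $[b_x]$ is not basic. Then the following are equivalent.
\begin{enumerate}[(a)]
\item The element $x$ is not a proper alcove element.
\item At some point of $IxI$, the local monodromy group is open in $G_{b_x}(F)\cap G^{\der}(\breve F)$.
\end{enumerate}
\end{corollary}
\begin{proof}
If (a) holds, then $IxI$ contains a basic element $g$ by \cite[Theorem~A]{GHN15}. The difference $\nu(b_x)-\nu(g)$ is dominant and non-zero. By Galois invariance, it is non-zero on each component of $\Phi$. So all $c_\alpha$ are positive, and Theorem~\ref{thm:main} gives (b).

If $x$ is a proper alcove element, then all Newton points on $IxI$ are congruent modulo the coroots of a proper standard Levi subgroup \cite[Corollary~3]{Sch23}. Thus $J\neq\Delta$ at every point, and (b) fails.
\end{proof}

Finally, we apply our proof to finite-dimensional deformation spaces. Let $\mathcal G$ be a reductive model of $G$ over $\mathcal O_F$. Let $\mu$ be a minuscule cocharacter of $\mathcal G$ over $\mathcal O_{\breve F}$, and let $g\in\mathcal G(\mathcal O_{\breve F})\mu(\pi)$. Denote by $P$ the parabolic subgroup on which $\mu$ has weights $\geq0$, and by $U\cong\mathbb G_a^e$ the opposite unipotent radical. For $u=(u_1,\dotsc,u_e)$, write $[u]$ for the point of $U$ with coordinates $[u_i]$. We call $\gamma=g[u]$, over the perfection of $k[[u_1,\dotsc,u_e]]$, the \emph{universal deformation} of $g$.

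\begin{proposition}\label{prop:deformation}
Let $Z\ni g$ be a closed admissible subset of $\mathcal G(\mathcal O_{\breve F})\mu(\pi)\mathcal G(\mathcal O_{\breve F})$ which is stable under $\sigma$-conjugation by $\mathcal G(\mathcal O_{\breve F})$. Let $\Spec k[[u]]/\mathfrak P$ be an irreducible component of the locus where the universal deformation lies in $Z$. Then the conclusions of Theorem~\ref{thm:main} hold for $R=(k[[u]]/\mathfrak P)^{\perf}$.
\end{proposition}
\begin{proof}
We check that $(R,\gamma)$ is versal. Given an arc $\iota$, write $u$ for $\iota(u)$ and choose $0\neq s\in\fm_C$ dividing all $u_i$. For $a\geq0$, let $\WW(s^aB)$ be the kernel of $\WW(B)\rightarrow\WW(B/s^a)$, and put $\mathfrak I_a=[s]\WW(s^aB)$. For large $n$, we have $\exp(\pi^nY_s)g[u]=g\epsilon[u]$ with $\epsilon\in\mathcal G(\WW(B))$ trivial modulo $\mathfrak I_0$.

Suppose more generally that $u\in(sB)^e$ and that $\epsilon$ is trivial modulo $\mathfrak I_a$. Write $\epsilon=\epsilon_P\epsilon_U$, with both factors trivial modulo $\mathfrak I_a$. The coordinates of $\epsilon_U$ are $[s]z$ with $z\in\WW(s^aB)^e$. Let $z_0$ be the zeroth digit of $z$, and put $u'=u+sz_0$. Then $\epsilon_U[u]=\epsilon_U'[u']$, where $\epsilon_U'$ has coordinates $[s]z'$ with
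\[
z'=[u/s]+z-[u/s+z_0].
\]
The vector $z'$ lies in $\WW(s^aB)^e$ and is divisible by $\pi$. It is thus the Verschiebung of $\sigma(z'/\pi)\in\WW(s^aB)^e$. It follows that $\theta=g\epsilon_P\epsilon_U'g^{-1}$ lies in $\mathcal G(\WW(B))$, and that $\sigma(\theta)$ is trivial modulo $[s^q]\WW(s^aB)\subseteq\mathfrak I_{a+1}$. Hence
\[
\theta^{-1}\,g\epsilon[u]\,\sigma(\theta)=g[u']\sigma(\theta)=g\epsilon'[u']
\]
with $\epsilon'$ trivial modulo $\mathfrak I_{a+1}$.

Since $\WW(B)=\varprojlim_a\WW(B/s^a)$, iterating this step converges. So $\exp(\pi^nY_s)g[u]$ is $\sigma$-conjugate under $\mathcal G(\WW(B))$ to $g[u^\infty]$, for some $u^\infty\in(sB)^e$. At $y=0$ every step is trivial, so $u^\infty$ specializes to $u$.

For large $n$, the assumptions on $Z$ show that $g[u^\infty]$ is a $B$-point of $Z$. The kernel of the map $k[[u]]\rightarrow B$ given by $u^\infty$ is therefore a prime ideal lying in the locus defined by $Z$. Setting $y=0$ shows that it is contained in $\mathfrak P$, so it equals $\mathfrak P$. This gives the required map $\iota_n$.
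\end{proof}

For $F=\Qp$ and $p>2$, Faltings' description of the universal deformation of a $p$-divisible group with tensors has the above form after perfection, up to $\sigma$-conjugation and a Frobenius twist. It also describes the completed local rings of Shimura varieties of Hodge type with hyperspecial level \cite[Section~1.5 and Proposition~2.3.5]{Kis10}. Proposition~\ref{prop:deformation} thus determines, up to finite index, the local monodromy of each Newton stratum, Ekedahl-Oort stratum and central leaf of such a variety, along every branch at every point of its closure.

\begin{thebibliography}{GHN15}
\bibitem[AN10]{AN10} J. Achter and P. Norman. \emph{Local monodromy of $p$-divisible groups}. Trans. Amer. Math. Soc. 362 (2010).
\bibitem[BS17]{BS17} B. Bhatt and P. Scholze. \emph{Projectivity of the Witt vector affine Grassmannian}. Invent. Math. 209 (2017).
\bibitem[Cha00]{Cha00} C.-L. Chai. \emph{Local monodromy for deformations of one dimensional formal groups}. J. Reine Angew. Math. 524 (2000).
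\bibitem[CO11]{CO11} C.-L. Chai and F. Oort. \emph{Monodromy and irreducibility of leaves}. Ann. of Math. 173 (2011).
\bibitem[DA23]{DA23} M. D'Addezio. \emph{Parabolicity conjecture of $F$-isocrystals}. Ann. of Math. 198 (2023).
\bibitem[DvH22]{DvH22} M. D'Addezio and P. van Hoften. \emph{Hecke orbits on Shimura varieties of Hodge type}. Preprint (2022).
\bibitem[dJ98]{dJ98} A. J. de Jong. \emph{Homomorphisms of Barsotti-Tate groups and crystals in positive characteristic}. Invent. Math. 134 (1998).
\bibitem[GHN15]{GHN15} U. G\"ortz, X. He and S. Nie. \emph{$P$-alcoves and nonemptiness of affine Deligne-Lusztig varieties}. Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).
\bibitem[Gro79]{Gro79} B. Gross. \emph{Ramification in $p$-adic Lie extensions}. Ast\'erisque 65 (1979).
\bibitem[HV11]{HV11} U. Hartl and E. Viehmann. \emph{The Newton stratification on deformations of local $G$-shtukas}. J. Reine Angew. Math. 656 (2011).
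\bibitem[He16]{He16} X. He. \emph{Kottwitz-Rapoport conjecture on unions of affine Deligne-Lusztig varieties}. Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
\bibitem[vHX21]{vHX21} P. van Hoften and L. X. Xiao. \emph{Monodromy and irreducibility of Igusa varieties}. Preprint (2021).
\bibitem[Igu68]{Igu68} J. Igusa. \emph{On the algebraic theory of elliptic modular functions}. J. Math. Soc. Japan 20 (1968).
\bibitem[Kat79]{Kat79} N. Katz. \emph{Slope filtration of $F$-crystals}. Ast\'erisque 63 (1979).
\bibitem[Kis10]{Kis10} M. Kisin. \emph{Integral models for Shimura varieties of abelian type}. J. Amer. Math. Soc. 23 (2010).
\bibitem[Kot85]{Kot85} R. Kottwitz. \emph{Isocrystals with additional structure}. Compositio Math. 56 (1985).
\bibitem[Lau10]{Lau10} E. Lau. \emph{Tate modules of universal $p$-divisible groups}. Compos. Math. 146 (2010).
\bibitem[RR96]{RR96} M. Rapoport and M. Richartz. \emph{On the classification and specialization of $F$-isocrystals with additional structure}. Compositio Math. 103 (1996).
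\bibitem[Sch23]{Sch23} F. Schremmer. \emph{Newton strata in Levi subgroups}. Manuscripta Math. Numbering as in the arXiv version of May 2023.
\bibitem[Str10]{Str10} M. Strauch. \emph{Galois actions on torsion points of one-dimensional formal modules}. J. Number Theory 130 (2010).
\bibitem[Tia09]{Tia09} Y. Tian. \emph{$p$-adic monodromy of the universal deformation of a HW-cyclic Barsotti-Tate group}. Doc. Math. 14 (2009).
\bibitem[TV21]{TV21} S. Trentin and E. Viehmann. \emph{Closure relations of Newton strata in Iwahori double cosets}. arXiv:2106.07284.
\bibitem[Tsu23]{Tsu23} N. Tsuzuki. \emph{Minimal slope conjecture of $F$-isocrystals}. Invent. Math. 231 (2023).
\bibitem[Zhu17]{Zhu17} X. Zhu. \emph{Affine Grassmannians and the geometric Satake in mixed characteristic}. Ann. of Math. 185 (2017).
\end{thebibliography}
\end{document}
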